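\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb, fullpage}

\newtheorem{theorem}{Theorem}[subsection]
\numberwithin{equation}{theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\calF{\mathcal{F}}
\def\calO{\mathcal{O}}
\def\gotha{\mathfrak{a}}
\def\gothm{\mathfrak{m}}
\def\gotho{\mathfrak{o}}
\def\gothp{\mathfrak{p}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Reduction of singularities for holomorphic and formal foliations of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
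We prove that a germ of a holomorphic foliation of codimension one, in any dimension, acquires simple singularities after a blowup supported in its singular locus. The same holds for formal foliations, and more generally on any excellent regular $\QQ$-scheme with enough derivations. We solve the problem at each valuation, and use compactness of the Riemann--Zariski space to reduce the global problem to embedded resolution of formal hypersurfaces.
\end{abstract}

\tableofcontents

\section{Introduction}

A semistable reduction theorem asserts that an integrable system of differential equations takes a logarithmic form once the underlying space has been suitably modified. In \cite{kedlaya-part2}, Kedlaya proposed to prove such statements one valuation at a time. That program has since been completed for overconvergent $F$-isocrystals \cite{kedlaya-part4}. Its counterpart for flat meromorphic connections, the existence of good formal structures after blowing up, is due to Mochizuki for algebraic connections \cite{mochizuki} and to Kedlaya on excellent schemes, hence for analytic germs \cite{kedlaya-good}.

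These results concern linear equations. Here we apply the method to the basic nonlinear system in characteristic $0$: one Pfaffian equation $\omega=0$, subject to the integrability condition $\omega\wedge d\omega=0$.

\subsection{Foliations and logarithmic models}

Call a tuple $(\lambda_i)$ in a $\QQ$-vector space \emph{nonresonant} if a relation $\sum n_i\lambda_i=0$ with $n_i\in\ZZ_{\geq0}$ forces $n_i\lambda_i=0$ for every $i$.

\begin{theorem}\label{T:germ}
Let $\omega\neq0$ be an integrable holomorphic $1$-form near $0\in\CC^n$, with zero set $\Sigma$. Over some neighborhood $\Delta$ of $0$, there is a blowup $\pi:M\to\Delta$ with center supported in $\Sigma$, such that $M$ is smooth, $\pi^{-1}(\Sigma)$ is a normal crossings divisor, and $\pi^*\omega$ has simple singularities. That is, at every point of $M$ it is proportional, in suitable formal coordinates, to a form of one of the following types.
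\begin{enumerate}
\item[(A)] $\sum\lambda_i\dlog t_i$, where $\lambda\neq0$ is nonresonant.
\item[(B)] $\sum p_i\dlog t_i+\psi(t_1^{p_1}\cdots t_n^{p_n})\sum\mu_i\dlog t_i$, where $0\neq p\in\ZZ_{\geq0}^n$, the power series $\psi$ has no constant term, and $(\mu_i)_{p_i=0}$ is nonresonant.
\end{enumerate}
\end{theorem}

This is a special case of our main result, whose terms are defined in Section~\ref{sec:simple}. We abbreviate ``strict normal crossings'' to SNC. A blowup is \emph{$U$-admissible} if its center is disjoint from $U$.

\begin{theorem}\label{T:main}
Let $X$ be an integral differential scheme, $D$ an SNC divisor, and $\calF$ a foliation of codimension one. Let $U$ be a dense open set on which $(\calF,D)$ is simple. Then there is a $U$-admissible blowup $\pi:X'\to X$ such that $X'$ is regular, $D'=\pi^{-1}(D\cup(X\setminus U))$ is an SNC divisor, and $(\calF,D')$ is simple at every point of $X'$.
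\end{theorem}

Besides holomorphic germs, this covers formal foliations and foliations on smooth varieties of characteristic $0$.

Theorem~\ref{T:germ} is due to Seidenberg for $n=2$ \cite{seidenberg}. For $n=3$ it is due to Cano and Cerveau in the nondicritical case \cite{cano-cerveau} and to Cano in general \cite{cano}. Cano's theorem is a foundation of the minimal model program for foliated threefolds \cite{cs}; see \cite{cs-survey} for the status of the problem in higher dimension. In arbitrary dimension, Fern\'andez-Duque \cite{fd-local} and Cano--Fern\'andez-Duque \cite{cfd} proved local uniformization of algebraic foliations along valuations of height 1 with trivial residue extension. Fern\'andez-Duque also showed how to pass from pre-simple to simple singularities \cite{fd-res}. Foliations which are pulled back from an already reduced foliation are treated in \cite{abtw,lclf}.

Our conclusion is less precise than Cano's in one respect: we do not factor $\pi$ into blowups with smooth invariant centers. The construction is also not functorial, so we make no claim about gluing it over an arbitrary complex manifold.

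\subsection{Valuations and reduction of singularities}

The passage from local to global in \cite[Proposition~3.3.4]{kedlaya-part2} works because logarithmic extensions can be pulled back. Simple singularities do not have this stability. The property of being \emph{locally a pullback} of a simple singularity does have it, however, and compactness yields a model on which this weaker property holds everywhere. On such a model, the foliation is controlled near each point by one formal hypersurface. Resolving these hypersurfaces is a problem about excellent schemes, and Temkin's localization argument \cite{temkin} assembles the solutions.

The local problem at a valuation of height 1 is governed by the seminorm defined by logarithmic forms (compare \cite{temkin-metric}). If $|\omega\wedge d\omega|<|\omega|^2$, we show that the seminorm of $\omega$ is attained on a model. The idea of working with an approximate integrability condition comes from \cite{fd-local,cfd}, where a statement of this kind is proved for trivial residue extension. Our proof instead follows the induction on transcendence defect of \cite{kedlaya-part4}. Since the hypothesis is approximate, the statement passes from polynomials to power series. If $|\omega|=0$, the equation is nearly linear close to the valuation. Finally, composite valuations are handled by the rescaling of \cite[Lemma~4.2.2]{kedlaya-part2}; compare also \cite{ns}.

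\subsection{Structure of the paper}

In Section~\ref{sec:simple}, we define simple points and characterize them without passing to the completion.

In Section~\ref{sec:valued}, we study logarithmic forms on valued fields and prove the result on approximately integrable forms.

In Section~\ref{sec:local}, we treat the local problem, first in height 1 and then for composite valuations.

In Section~\ref{sec:global}, we deduce the two theorems above.

\section{Simple points of foliations}\label{sec:simple}

The formal theory in this section is essentially that of \cite{cano-cerveau,cano}. We give proofs because we need it at nonclosed points.

\subsection{Differential schemes}

All schemes are separated $\QQ$-schemes. We use resolution of singularities in the following form.

\begin{theorem}[Hironaka, Temkin]\label{T:res}
Let $X$ be an integral noetherian excellent $\QQ$-scheme, and $Z$ a proper closed subset. There is a blowup of $X$ which is regular, on which the inverse image of $Z$ is an SNC divisor, and whose center avoids the locus where $X$ is already regular and $Z$ is already an SNC divisor.
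\end{theorem}
\begin{proof}
Apply \cite[Theorem~1.1]{temkin}, then blow up the strata along which components of the divisor cross themselves. A composition of admissible blowups is an admissible blowup \cite[\S2.1]{temkin}.
\end{proof}

\begin{defn}
A \emph{differential scheme} is a noetherian, excellent, regular scheme $X$ with a finite locally free quotient $\Omega=\Omega_X$ of $\Omega_{X/\QQ}$, satisfying two conditions.
\begin{enumerate}
\item[(a)] The exterior derivative descends to $\wedge^\bullet\Omega$.
\item[(b)] At each point, $d:\gothm/\gothm^2\to\Omega\otimes\kappa$ is injective, where $\kappa$ is the residue field.
\end{enumerate}
The \emph{rank} of $X$ is that of $\Omega$. The cokernel in (b) is denoted $\Omega_\kappa$.
\end{defn}

Examples include smooth varieties, and the spectrum of the ring of functions holomorphic near a closed polydisc, each with its usual $1$-forms. Local rings of a differential scheme and their completions are again differential. For these facts, which rest on the Jacobian criterion, see \cite[\S30]{matsumura} and \cite[\S3]{kedlaya-good}.

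For $Y$ essentially of finite type over $X$, let $\Omega_Y$ be the quotient of $\Omega_{Y/\QQ}$ by the submodule generated by $\ker(\Omega_{X/\QQ}\to\Omega_X)$. If $Y$ is regular, it is then a differential scheme, as one checks for affine spaces over $X$ and for their regular closed subschemes. For an extension $\kappa'/\kappa$ of residue fields arising in this way, $\Omega_\kappa\otimes\kappa'\to\Omega_{\kappa'}$ is injective by separability.

A morphism of differential schemes compatible with $d$ is \emph{$d$-\'etale} if it induces an isomorphism on $\Omega$. \'Etale morphisms and completions are examples. By (b), under such a morphism a regular system of parameters at the image of a point extends to a regular system of parameters at the point.

\begin{convention}
Let $A$ be a differential local ring with regular parameters $t=(t_1,\dots,t_c)$. Complete the $dt_i$ to a basis of $\Omega$ by forms $du_j$. The dual derivations commute. Taylor's formula identifies $\widehat A$ with $\kappa[[t]]$, where $\kappa$ is the common kernel of the $\partial/\partial t_i$. Put
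\[
\xi_i=t_i\,\partial/\partial t_i,\qquad E=\textstyle\sum_i\xi_i.
\]
We write $\Omega(\log s)$ for the forms with logarithmic poles along a subfamily $s$ of the parameters, and $\Omega(t)$ when all parameters are used. Thus
\[
\Omega(t)\otimes\kappa=\textstyle\bigoplus_i\kappa\dlog t_i\oplus\Omega_\kappa.
\]
The \emph{residue} of an element of $\Omega(t)$ is its component in $\kappa^c$. A \emph{monomial} is a unit times $t^m$, with $m\in\ZZ^c$.
\end{convention}

Under a local homomorphism carrying the $t_i$ to monomials, residues are multiplied by the matrix of exponents. This matrix is nonnegative, and each $t_i$ receives a nonzero exponent vector. Hence nonresonant residues remain nonresonant, and nonzero nonresonant residues remain nonzero.

\subsection{Simple points}

\begin{defn}
A \emph{foliation} $\calF$ (always of codimension one) on an integral differential scheme is the line spanned over the function field by a rational form $\omega\neq0$ with $\omega\wedge d\omega=0$. A prime divisor $h=0$ is \emph{invariant} if $\omega\wedge dh\equiv0\pmod h$ at its generic point, for a generator $\omega$ which is regular and nonvanishing there.

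For $D$ an SNC divisor, $(\calF,D)$ is \emph{simple} at $x$ if there are regular parameters $t$ of $\widehat\calO_x$, including equations of the components of $D$, and a generator $\omega_1$ of $\calF$ over $\Frac\widehat\calO_x$, such that:
\begin{enumerate}
\item[(a)] $\omega_1\in\Omega(t)\setminus\gothm\Omega(t)$, and its residue is nonresonant (possibly zero);
\item[(b)] at most one polar component of $\omega_1$ lies outside $D$.
\end{enumerate}
We call $\omega_1$ a \emph{simple generator}.
\end{defn}

Contracting $\omega\wedge d\omega=0$ with a derivation $\xi$ gives
\begin{equation}\label{eq:contract}
\omega(\xi)\,d\omega=\omega\wedge\bigl(L_\xi\omega-d(\omega(\xi))\bigr).
\end{equation}

\begin{lemma}\label{L:residue}
Let $\omega\in\Omega(t)\setminus\gothm\Omega(t)$ be integrable, with reduction $\sum\lambda_i\dlog t_i+\eta$, where $\eta\in\Omega_\kappa$.
\begin{enumerate}
\item[(a)] If $\lambda=0$, then $\omega$ has no poles and $\eta$ is integrable.
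\item[(b)] If $\lambda\neq0$, then after multiplying $\omega$ by a unit we have $d\lambda_i=0$ for all $i$, and $d\eta=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Note that $L_{\xi_i}\omega\in t_i\Omega(t)$. For (b), arrange that $\omega(\xi_i)=1$ for some $i$. Then \eqref{eq:contract} gives $d\omega\equiv0\pmod{t_i}$, which implies the claim.

For (a), integrability of $\eta$ follows by reduction. Put $a=\omega(\xi_i)$ and work modulo $t_i$. Then $a\,d\omega=da\wedge\omega$, so
\[
a\,\iota_Ed\omega=E(a)\omega-\omega(E)\,da.
\]
Both $\omega(E)$ and $\iota_Ed\omega=L_E\omega-d(\omega(E))$ vanish modulo $\gothm$. If $a$ had finite order $m\geq1$, we would get $ma\omega\in\gothm^{m+1}\Omega(t)$, which is false. So $t_i$ divides $a$.
\end{proof}

A nonzero rational function killed by $d$ has no zeros or poles on a differential scheme, since its logarithmic derivative has no residues. These functions, the \emph{constants}, together with $0$ form a field which embeds in every residue field.

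\begin{lemma}\label{L:invariant}
At a simple point, every invariant prime divisor of $\Spec\widehat\calO_x$ is a polar component of a given simple generator.
\end{lemma}
\begin{proof}
Let $h\in\kappa[[t]]$ define the divisor, and let $\lambda$ be the residue of $\omega_1$. Take $n\in\kappa^c$ with $n\cdot\lambda=0$. Since $\omega_1$ is part of a basis of $\Omega(t)$, there is a logarithmic derivation $\xi\equiv\sum n_i\xi_i\pmod\gothm$ with $\omega_1(\xi)=0$. Invariance gives $\xi h\in(h)$. Hence for any positive weights on the $t_i$, the initial form of $h$ is an eigenvector of $\sum n_i\xi_i$.

The difference of two exponents in that initial form therefore lies in $\kappa\lambda$. A nonzero difference has entries of both signs, contrary to nonresonance. So the Newton polyhedron of $h$ has no compact edge, and $h$ is a monomial. Finally, if $\omega_1$ has no pole along $t_i=0$, its restriction to this divisor is nonzero, so the divisor is not invariant.
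\end{proof}

\subsection{Standard position}

\begin{defn}
A generator $\omega\in\Omega(\log D)$ of $\calF$ over a local ring $A$, not necessarily complete, is in \emph{standard position} if one of the following holds. In both cases $t$ includes equations of the components of $D$.
\begin{enumerate}
\item[(I)] For regular parameters $t$, we have $\omega\notin\gothm\Omega(t)$, and the residue of $\omega$ is nonresonant. We then put $\omega_1=\omega$.
\item[(II)] For regular parameters $(t,y)$, with $y$ a single element, we have
\[
\omega\equiv y\,\omega_1\pmod{(t)\Omega(\log t)},
\]
where $\omega_1\in\Omega(t,y)$ has nonzero nonresonant residue.
\end{enumerate}
\end{defn}

In (II), $\omega$ determines the reduction of $\omega_1$ modulo $\gothm$. Neither the condition nor the coefficients of this reduction change when $y$ is replaced by $y-\varphi$ with $\varphi\in(t)$, because $d\varphi\in(t)\Omega(\log t)$.

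\begin{lemma}\label{L:standard}
The pair $(\calF,D)$ is simple at $x$ if and only if some generator is in standard position over $\calO_x$. At a simple point, one may take any generator whose coefficients in $\Omega(\log D)$ have no common factor. In case (II), $\omega/(y-\varphi)$ is a simple generator for some $\varphi\in(t)\kappa[[t]]$, and it has the same reduction as $\omega_1$.
\end{lemma}
\begin{proof}
Suppose $x$ is simple, and let $\omega$ have coefficients without common factor. If the simple generator has no pole outside $D$, then $\omega$ is a unit multiple of it, and (I) holds for any choice of the remaining parameters. If it has a further pole $\widehat y=0$, then $\omega$ is a unit multiple of $\widehat y\omega_1$. Choose parameters $(t,y)$ in $\calO_x$ with $y\equiv\widehat y\pmod{\gothm^2}$. Then $\widehat y$ is a unit multiple of $y-\varphi$ with $\varphi\in(t)$. So (II) holds over $\widehat\calO_x$, and over $\calO_x$ by faithful flatness.

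Conversely, only (II) needs an argument. Write $\omega=b\,dy+\eta$ with no $dy$ in $\eta$, and let $(\lambda,\lambda_y)$ be the residue of $\omega_1$. The elements
\[
c_m=m\lambda_y+\textstyle\sum_i\lambda_i\qquad(m\geq1)
\]
are nonzero by nonresonance. Let $E$ be the Euler derivation in $t$ alone. Consider the equation
\[
b(t,\varphi)\,E\varphi+\eta(E)(t,\varphi)=0,\qquad\varphi\in(t)\kappa[[t]].
\]
Its part of degree $m$ expresses $c_m\varphi_m$ in terms of the parts of $\varphi$ of lower degree, so it has a solution.

Replace $y$ by $y-\varphi$. Then $\beta=\eta|_{y=0}$ lies in $(t)\Omega(\log t)$ and satisfies $\beta(E)=0$. Along $y=0$, the $dy$-component of $\omega\wedge d\omega=0$ reads $b\,d\beta=\beta\wedge(\partial_y\eta-db)$. Contracting with $E$ gives
\[
b\,L_E\beta+\bigl((\partial_y\eta)(E)-Eb\bigr)\beta=0.
\]
If $\beta_m$ were the lowest nonzero homogeneous part of $\beta$, this would give $c_m\beta_m=0$. Hence $\beta=0$, and $\omega/y$ is a simple generator.
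\end{proof}

In particular, Lemma~\ref{L:residue}(b) applies to the reduction of $\omega_1$ in case (II) as well.

\begin{lemma}\label{L:persist}
Suppose $(\calF,D)$ is simple at $\zeta\in X$. There is a dense open subset $Z$ of the closure of $\zeta$ such that, for any $d$-\'etale $X'\to X$, every point of $X'$ over $Z$ is simple. In particular, the simple locus is open in the constructible topology.
\end{lemma}
\begin{proof}
Put $\omega$ in standard position, with parameters $p=t$ or $p=(t,y)$, and let $\lambda$ be the residue of $\omega_1$. Shrink $X$ so that the defining relations hold on $X$, the $dp_i$ are part of a basis of $\Omega$, and $Z=V(p)$ is the closure of $\zeta$. At a point $x'$ over $Z$, extend $p$ to regular parameters $(p,q)$.

If $\lambda\neq0$, we may take its entries to be constants. The residue of $\omega_1$ at $x'$ is then $(\lambda,0)$, which is nonzero and nonresonant. So $\omega$ is still in standard position.

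If $\lambda=0$, then $\omega$ has no poles, and we may assume that its restriction to $Z$ vanishes nowhere. If its image in $\Omega_{\kappa(x')}$ is nonzero, then (I) holds at $x'$. Otherwise we may choose $q$ to contain an element $y$ with $\omega\equiv dy$ modulo $\gothm\Omega$ and the $dp_i$. Then (II) holds with residue $(0,\dots,0,1)$.
\end{proof}

The last paragraph, with $p$ empty, also shows that a point outside $D$ is simple if $\calF$ has a regular nonvanishing generator there. We now recover the classical normal forms.

\begin{prop}\label{P:normal}
Suppose $(\calF,D)$ is simple everywhere, and $\Omega_{\kappa(x)}=0$. Then $\calF$ has a generator of type (A) or (B) over $\widehat\calO_x$.
\end{prop}
\begin{proof}
Identify vectors in $\kappa^c$ with combinations of the $\dlog t_i$, and write $\omega_1=\lambda+\sum_{m\neq0}t^m\alpha_m$. Choose $j$ with $\lambda_j\neq0$. Let $m$ have least degree among the exponents outside $\kappa\lambda$ which occur. Integrability gives $\lambda\wedge m\wedge\alpha_m=0$, so $\alpha_m=a\lambda+bm$. Multiplication by $1-at^m$ and the substitution $t_j\mapsto t_j(1-bt^m/\lambda_j)$ remove this term, at the cost of terms of higher degree.

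In the limit we obtain either (A), or a series $\alpha(t^p)$ with $p\in\ZZ_{\geq0}^c$ proportional to $\lambda$. In the second case integrability says that $\alpha\wedge\alpha'\wedge p=0$. Thus $\alpha$ is a scalar series times a fixed vector $\mu$ modulo $p$. Division by a unit gives a form $\omega_1$ of the shape (B).

Suppose $\psi$ and $\mu'=(\mu_i)_{p_i=0}$ are nonzero. The point of $\Spec\widehat\calO_x$ defined by the $t_i$ with $p_i=0$ is simple by Lemma~\ref{L:persist}. There $\omega_1$ has the nonzero residue $\psi\mu'$, and its polar components are invariant. By Lemma~\ref{L:invariant}, it is a unit multiple of a simple generator. So $\mu'$ is nonresonant.
\end{proof}

\section{Logarithmic forms on valued fields}\label{sec:valued}

\subsection{Charts}

\begin{defn}
Let $S$ be an affine differential scheme. Let $K$ be algebraic over the function field of an integral $S$-scheme of finite type. Let $v$ be a valuation on $K$ centered on $S$, with ring $\gotho$, maximal ideal $\gothm_v$, residue field $\kappa_v$, and value group $\Gamma$.

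A \emph{chart} is a regular local ring $A$ dominated by $\gotho$, essentially of finite type over $S$, with $K$ algebraic over $\Frac A$, together with regular parameters $t$. A chart \emph{refines} $A$ if it contains $A$ and makes the $t_i$ monomials. By Theorem~\ref{T:res}, the charts form a directed set. On all sufficiently fine charts, a given element of $K^\times$ is a monomial and a given element of $\gotho$ is regular.

Let $\Lambda=\Lambda_K\subseteq\Omega_K$ be the $\gotho$-span of $\dlog K^\times$, and $\Lambda^q$ the span of its $q$-fold products. Then
\[
\Lambda=\bigcup_A\Omega_A(t),\qquad\gothm_v\Lambda=\bigcup_A\gothm_A\Omega_A(t).
\]
Sending a form with residue $\lambda$ to $\sum v(t_i)\otimes\lambda_i$ defines a map $\res:\Lambda/\gothm_v\Lambda\to\Gamma\otimes\kappa_v$, with $\res\dlog g=v(g)\otimes1$. We call $\omega\in\Omega_K$ \emph{logarithmic at $v$} if $f\omega\in\Lambda\setminus\gothm_v\Lambda$ for some $f\in K$.
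\end{defn}

\begin{lemma}\label{L:closed}
If $\theta\in\Omega_K$ and $d\theta\in\Lambda^2$, then $\theta\in dK+\Lambda$.
\end{lemma}
\begin{proof}
Choose a chart with $\theta\in t^{-m}\Omega(t)$, $m\geq0$, and $d\theta\in\wedge^2\Omega(t)$. If $m_i>0$, Cartan's formula gives $d(\theta(\xi_i))\equiv L_{\xi_i}\theta\equiv-m_i\theta$ modulo $t_it^{-m}\Omega(t)$. We conclude by induction on $\sum m_i$.
\end{proof}

\begin{lemma}\label{L:toric}
Let $\eta\in\Lambda$, and let $\mu$ be its residue on a sufficiently fine chart.
\begin{enumerate}
\item[(a)] The tuple $\mu$ is nonresonant.
\item[(b)] Fix in advance a nonzero nonresonant tuple $\lambda$ in $\kappa_v$, and a sum $\ell=\sum e_i\lambda_i$ with all $e_i\in\ZZ_{>0}$. Then $(\lambda,(\mu_j+N\ell)_j)$ is nonresonant for large $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V$ be $0$ in (a), and the $\QQ$-span of the $\lambda_i$ in (b). On some chart, write $\mu\equiv\sum c_\alpha m_\alpha$ modulo $V$, with integer vectors $m_\alpha$ and with $c_\alpha\in\kappa_v/V$ linearly independent over $\QQ$. Change signs so that $t^{m_\alpha}\in\gotho$. On any refinement containing these elements, the vectors $m_\alpha$ become nonnegative. Then $\mu$ is nonresonant modulo $V$, which proves (a).

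In (b), a nonnegative relation can therefore involve only those $j$ with $\mu_j\in V$. By nonresonance, there is a linear functional $V\to\QQ$ which is positive on every nonzero $\lambda_i$. For large $N$, it is also positive on $\mu_j+N\ell$ for all such $j$.
\end{proof}

\begin{lemma}\label{L:tame}
Suppose $K$ is algebraically closed, and algebraic over a subfield $K'$ containing the image of $\calO(S)$. Then $\Lambda$ is spanned by $\dlog K'^\times$.
\end{lemma}
\begin{proof}
Given $f\in K^\times$, choose a chart $A$ of $K'$ on which the nonzero coefficients and the discriminant of the minimal polynomial of $f$ are monomials. By Abhyankar's lemma, $f$ is a monomial on $A^{\mathrm{sh}}[t^{1/e}]\subseteq\gotho$ for some $e$. So $\dlog f\in\Omega_A(t)\otimes\gotho$.
\end{proof}

\subsection{The logarithmic seminorm}

For $K$ algebraically closed and $v$ of height 1, with absolute value $|\cdot|$, define
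\[
|\alpha|=\inf\{|c|:c\in K^\times,\ \alpha\in c\Lambda^q\}\qquad(\alpha\in\wedge^q\Omega_K).
\]
This is a seminorm, with $|d\alpha|\leq|\alpha|$ and $|\alpha\wedge\beta|\leq|\alpha||\beta|$. Elements of $\Lambda\setminus\gothm_v\Lambda$ have seminorm $1$.

\begin{convention}
For the rest of this section, $S=\Spec\kappa$ for a field $\kappa$, the field $K$ is algebraically closed, and $v$ has height 1.
\end{convention}

We need an approximate Poincar\'e lemma.

\begin{lemma}\label{L:poincare}
Let $\theta\in\Lambda$ and put $\nabla=d+\theta\wedge$. Let $0<\rho<r$ satisfy $r|d\theta|<\rho$, and suppose $\res(\theta+\dlog g)\neq0$ whenever $\rho<|g|<r$. If $\eta\in\Omega_K$ satisfies $|\eta|<r$ and $|\nabla\eta|<\rho$, then $|\eta-\nabla c|\leq\rho$ for some $c\in K$ with $|c|<r$.
\end{lemma}
\begin{proof}
Choose a chart $A$ and exponents $p,q$, with $|t^p|<r$ and $|t^q|\leq\rho$, such that
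\[
\theta\in\Omega(t),\qquad\eta\in t^p\Omega(t),\qquad\nabla\eta,\ t^pd\theta\in t^q\wedge^2\Omega(t).
\]
Put $I=t^pA$, and let $J$ be generated by the monomials in $I$ of absolute value at most $\rho$. Then $I\cap t^qA\subseteq J$. So $\nabla$ makes $(I/J)\otimes\wedge^\bullet\Omega(t)$ a complex, in which $\eta$ is a cocycle.

Since $v$ has height 1, $I/J$ has finite length. It has a filtration by monomial submodules with quotients $\kappa_At^m$, where $\rho<|t^m|<r$. On the corresponding graded piece of the complex, $\nabla\iota_{\xi_i}+\iota_{\xi_i}\nabla$ is multiplication by the class of $m_i+\theta(\xi_i)$. By hypothesis this is nonzero for some $i$. So the complex is acyclic, and the claim follows.
\end{proof}

Suppose now that $K$ is algebraic over $K_1(y)$, where $K_1\supseteq\kappa$ is algebraically closed, $y\notin K_1$, and $K/K_1$ is immediate. For $a\in K_1$ put $\rho_a=|y-a|$. Since the extension is immediate, the infimum $\rho$ of the $\rho_a$ is not attained. For a polynomial form
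\[
\alpha=\sum_jz^j(\alpha_j+dz\wedge\beta_j),\qquad z=y-a,\quad\alpha_j,\beta_j\in\wedge^\bullet\Omega_{K_1},
\]
put $\|\alpha\|_a=\max_j\{|\alpha_j|\rho_a^j,|\beta_j|\rho_a^{j+1}\}$, using the seminorm of $K_1$.

\begin{lemma}\label{L:gauss}
With this notation, the following hold.
\begin{enumerate}
\item[(a)] $K_1[y]$ is dense in $K$.
\item[(b)] $\Lambda$ is the increasing union of $(\Lambda_{K_1}\otimes\gotho)\oplus\gotho\dlog(y-a)$ as $\rho_a$ decreases to $\rho$. In particular, passage from $K_1$ to $K$ preserves seminorms and logarithmic forms.
\item[(c)] For a polynomial form $\alpha$, $\|\alpha\|_a$ decreases to $|\alpha|$ as $\rho_a$ decreases to $\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\rho_{a'}<\rho_a$, then
\[
y-a=(a'-a)(1+x),\qquad x=(y-a')/(a'-a),\quad|x|<1.
\]
Thus $K_1[y]$ is dense in $K_1(y)$. In residue characteristic $0$, an immediate algebraic extension lies in the henselization, hence in the completion. This proves (a). The same formula and Lemma~\ref{L:tame} give (b).

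In (c), monotonicity and the bound $|\alpha|\leq\|\alpha\|_a$ follow from $|d(a'-a)|\leq|a'-a|$ and $|dz|\leq\rho_a$. Suppose $\alpha\in c\Lambda^q$. Finitely generated submodules of $\Lambda_{K_1}$ are free. So by (b), for some $a$ we can write
\[
\alpha=\sum P_ie_i+d(y-a)\wedge\sum Q_je'_j,
\]
with $e_i\in\Lambda_{K_1}^q$, $e'_j\in\Lambda_{K_1}^{q-1}$, and $P_i,Q_j\in K_1[y]$ satisfying $|P_i|\leq|c|$ and $|Q_j|\rho_a\leq|c|$. If $a'$ is closer to $y$ than all roots of a polynomial $P$, then $\|P\|_{a'}=|P|$. Hence $\|\alpha\|_{a'}\leq|c|$ for $\rho_{a'}$ near $\rho$.
\end{proof}

\subsection{Approximately integrable forms}

\begin{theorem}\label{T:approx}
If $\omega\in\Omega_K$ satisfies $|\omega\wedge d\omega|<|\omega|^2$, then $\omega$ is logarithmic at $v$.
\end{theorem}
\begin{proof}
Neither the hypothesis nor the conclusion changes if we multiply $\omega$ by an element of $K^\times$, or add a form of seminorm less than $|\omega|$.

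Choose elements $x_i$ whose values form a $\QQ$-basis of $\Gamma$, and elements $u_j$ lifting a transcendence basis of $\kappa_v/\kappa$. The valuation on $\kappa(x,u)$ is monomial. Let $K_0$ be the algebraic closure of this field in $K$. By Lemma~\ref{L:tame}, $\Lambda_{K_0}$ is free on the $\dlog x_i$, the $du_j$, and a basis of $\Omega_\kappa$. So every nonzero form on $K_0$ is logarithmic.

The extension $K/K_0$ is immediate. By induction on its transcendence degree, we may place ourselves in the setting of Lemma~\ref{L:gauss} and assume the theorem for $K_1$. If $\rho=0$, then $\Omega_{K_1}$ is dense in $\Omega_K$ and we are done. Assume $\rho>0$.

\emph{Normalization.} By scaling and approximation, we may write
\[
\omega=b\,dz+\eta,\qquad\eta=\sum_{j=0}^e\theta_jz^j,\qquad z=y-a,
\]
with $b\in\{0,1\}$ and with $\theta_j\in\Omega_{K_1}$ depending on $a$. Put $\nu=|\omega|$, so that $\nu\geq|b|\rho$. If $b=1$ and $\nu>\rho$, we can discard $dz$ for $\rho_a$ near $\rho$. So we may assume that $b=0$, or that $b=1$ and $\nu=\rho$.

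If $e\geq1$, then $\theta_e$ is independent of $a$ and $|\theta_e|\rho^e\leq\nu$. When this inequality is strict, we can likewise discard the top term. So we may assume that $e=0$ or $|\theta_e|\rho^e=\nu$. If $b=e=0$, the induction hypothesis finishes the proof. We show that no other case occurs.

Writing $d_1$ for differentiation of the coefficients $\theta_j$, we have
\begin{equation}\label{eq:expand}
\omega\wedge d\omega=\eta\wedge d_1\eta+dz\wedge(b\,d_1\eta-\eta\wedge\partial_z\eta).
\end{equation}
Fix $\delta<1$ with $\|\omega\wedge d\omega\|_a\leq\delta\nu^2$ for all $\rho_a$ near $\rho$, and take such an $a$. If $e\geq1$, the coefficient of $z^{2e}$ gives $|\theta_e\wedge d\theta_e|\leq\delta|\theta_e|^2$. By induction, there is then $f\in K_1$ with
\[
\vartheta=f\theta_e\in\Lambda_{K_1}\setminus\gothm_v\Lambda_{K_1}.
\]

\emph{Case 1: $e\geq2$, or $e=1$ and $b=0$.} The coefficient of $z^{2e-2}dz$ in \eqref{eq:expand} gives
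\[
|bf\,d\theta_{2e-2}-\theta_{e-1}\wedge\vartheta|\leq\delta|\theta_e|\rho.
\]
The first term vanishes unless $b=1$ and $e=2$. In that case it belongs to $\Lambda_{K_1}^2$, and $|\theta_e|\rho=1$. So in all cases $\theta_{e-1}\wedge\vartheta\in c\Lambda_{K_1}^2$ with $|c|\leq|\theta_e|\rho$. Now $\vartheta$ is part of a basis of every finitely generated submodule of $\Lambda_{K_1}$ containing it. Therefore
\[
\theta_{e-1}\in K_1\theta_e+c\Lambda_{K_1}.
\]
Replacing $a$ by $a'$ adds $e(a'-a)\theta_e$ to $\theta_{e-1}$. So there is $a^*$ for which $|\theta_{e-1}|\leq|\theta_e|\rho$. Whenever $\rho_{a'}<\rho_{a^*}$, we have $|a'-a^*|=\rho_{a^*}>\rho$, and hence
\[
\|\omega\|_{a'}\geq\rho_{a^*}|\theta_e|\rho^{e-1}=(\rho_{a^*}/\rho)\,\nu.
\]
This contradicts Lemma~\ref{L:gauss}(c).

\emph{Case 2: $b=1$ and $e\leq1$.} Here $\nu=\rho$. Put $\theta=\theta_1$. It is either zero or logarithmic of seminorm $1$, so $\theta\in\Lambda_{K_1}$. With $\nabla=d+\theta\wedge$ we have $\omega=\nabla z+\theta_0$. The coefficient of $dz$ in \eqref{eq:expand} is $\nabla\theta_0+z\,d\theta$. Thus $|\nabla\theta_0|\leq\delta\rho$ and $|d\theta|\leq\delta$.

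The equation $\res(\theta+\dlog g)=0$ holds for at most one value of $|g|$. Choose $r>\rho$ such that $\delta r<\rho$ and this value is not in $(\rho,r)$. Then choose $a$ so that also $\|\omega\|_a<r$. Lemma~\ref{L:poincare} gives $c\in K_1$ with $|c|<r$ and $|\theta_0-\nabla c|\leq\rho$. The element $z^*=z+c$ satisfies $\rho<|z^*|<r$, and
\[
\omega=z^*(\theta+\dlog z^*)+(\theta_0-\nabla c).
\]
The form $\theta+\dlog z^*$ has nonzero image under $\res$, so it has seminorm $1$. Hence $|\omega|=|z^*|>\rho$, a contradiction.
\end{proof}

\section{The local problem}\label{sec:local}

We now produce a simple point at the center of a given valuation. As in \cite{kedlaya-part2}, we allow a finite extension of the function field. It will be removed in Section~\ref{sec:global}.

\subsection{Valuations of height 1}

\begin{prop}\label{P:height1}
Let $B=\kappa[[t]]$ be a complete differential local ring with a foliation $\calF$. Let $v$ be a valuation of height 1 on an algebraic closure $K$ of $\Frac B$, dominating $B$. Then $\calF$ has a generator in standard position on some chart of $K$ over $B$.
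\end{prop}
\begin{proof}
Let $F$ be the algebraic closure of $\kappa(t)$ in $K$. It is dense in $K$, because its completion is algebraically closed and contains $B$. We have $\Omega_K=\Omega_F\otimes K$.

For nonzero $g\in B$, write $g=P+g'$ with $P\in\kappa[t]$ and $g'\in\gothm_B^N$. Since $dg'\in\gothm_B^{N-1}\Omega_B$, taking $N$ large shows that $\dlog g\in\Lambda_F\otimes\gotho$. By Lemma~\ref{L:tame}, $\Lambda_K=\Lambda_F\otimes\gotho$. So passage from $F$ to $K$ preserves seminorms and logarithmic forms.

Let $\omega\in\Omega_B$ generate $\calF$. If $|\omega|>0$, approximate $\omega$ by a form on $F$ and apply Theorem~\ref{T:approx}. It follows that $\omega$ is logarithmic. By Lemma~\ref{L:toric}(a), a multiple of $\omega$ satisfies (I) on a fine chart.

Suppose $|\omega|=0$. Nonzero elements of $\Omega_\kappa\otimes K$ are logarithmic. So the coefficient $b$ of $dy$ in $\omega$ is nonzero for one of the parameters, say $y=t_c$. Let $K_1\subset F$ be the algebraic closure of $\kappa(t_1,\dots,t_{c-1})$, and put $\partial=\partial/\partial y$. By Lemma~\ref{L:tame}, $\Lambda_K$ is spanned by $\dlog K_1^\times$ and the forms $\dlog(y-a)$ with $a\in K_1$. If $\rho=\inf_a|y-a|$ were positive, we would get $|b|\leq|\omega|/\rho=0$. So $\rho=0$ and $K_1$ is dense in $K$. By Lemma~\ref{L:gauss}, $\Omega_{K_1}$ maps isometrically onto a dense subspace of $\Omega_K$, and likewise for $2$-forms.

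Put $\omega'=\omega/b$. By \eqref{eq:contract}, $d\omega'=\omega'\wedge L_\partial\omega'$. Applying $L_\partial$ gives $d(L_\partial\omega')=\omega'\wedge L_\partial^2\omega'$. The form $b^{-1}L_\partial\omega$ differs from $L_\partial\omega'$ by a multiple of $\omega$, so its derivative has seminorm $0$. Choose $\theta\in\Omega_{K_1}$ with
\[
|\theta-b^{-1}L_\partial\omega|<1.
\]
Then $|d\theta|<1$. By Lemma~\ref{L:closed}, either $\theta\in\Lambda_{K_1}$, or $\theta\in dg+\Lambda_{K_1}$ for some $g\in K_1$ with $|g|>1$.

Choose $\epsilon\in K_1^\times$ with $|\epsilon|<|b|$. If $\theta\in\Lambda_{K_1}$, take $\epsilon$ to be a large power of the product of the parameters of a fine chart. By Lemma~\ref{L:toric}(b), we can then ensure that the residue of $\theta+\dlog\epsilon$, with an extra entry $1$ appended, is nonresonant on this chart and its refinements.

Let $\omega_N$ and $b_N$ be the polynomial truncations of $\omega$ and $b$ modulo $\gothm_B^N$. For $a\in K_1$, let $\alpha,\alpha'\in\Omega_{K_1}$ and $b_0\in K_1$ be obtained from $\omega_N$, $L_\partial\omega_N$, and $b_N$ by substituting $a$ for $y$. As $N\to\infty$ and $a\to y$, they tend to $\omega$, $L_\partial\omega$, and $b$. So we can arrange that
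\[
|y-a|<|\epsilon|,\qquad|b_0|=|b|,\qquad|\alpha|<|\epsilon b_0|,\qquad|\alpha'/b_0-\theta|<1.
\]
We can also arrange that all monomials of degree $N$ in $t_1,\dots,t_{c-1},a,\epsilon$ have absolute value at most $|\epsilon|^2$. Put $z=(y-a)/\epsilon$.

Let $A_1$ be a sufficiently fine chart of $K_1$ over $\kappa$, with parameters $s$. Let $A$ be the localization of $A_1[z]\otimes_{\kappa[t]}B$ at $(s,z)$. Its completion is $\widehat A_1[[z]]$, so it is regular with parameters $(s,z)$. The map $A\to K$ is injective, since $A$ is a domain algebraic over $B$. Thus $A$ is a chart over $B$.

We have $\gothm_B^N\subseteq\epsilon^2A$, and Taylor expansion gives
\[
\omega\equiv\alpha+\epsilon z\alpha'+b_0\,d(\epsilon z)\pmod{\epsilon^2\Omega_A(\log s)}.
\]
Since $A_1$ is sufficiently fine, our inequalities imply
\[
\frac{\omega}{\epsilon b_0}\equiv z\,(\dlog z+\dlog\epsilon+\theta)\pmod{(s)\Omega_A(\log s)}.
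\]
If $\theta\in\Lambda_{K_1}$, this is (II). Otherwise $g^{-1}$ is a monomial in $s$ with nonzero exponent $m\geq0$. After division by $g$, we obtain (II) with residue $(-m,0)$.
\end{proof}

\subsection{Composite valuations}

\begin{convention}
In this subsection, $R$ is a domain of finite type over an affine differential scheme, and $v$ is a valuation on $\Frac R$ which is nonnegative on $R$. Let $w$ be a coarsening of $v$, with center $\gothp\neq0$ on $R$. Let $\overline v$ be the induced valuation on $\kappa(\gothp)$. Assume that $R_\gothp$ is regular, with parameters $p_i\in R$. Fix $g\in R\setminus\gothp$ such that $R[1/g]$ is regular, and such that over it the $p_i$ generate $\gothp$ and the $dp_i$ are part of a basis of $\Omega$.
\end{convention}

Consider a regular local ring $\overline A$ at the center of $\overline v$ on the blowup of $R/\gothp$ along an ideal $\gotha$. Suppose that $s$ is part of a regular system of parameters of $\overline A$, and that $g$ and a generator of $\gotha\overline A$ are monomials in $s$. By Theorem~\ref{T:res}, there are arbitrarily fine charts of this kind, with $s$ a full system of parameters.

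Let $T\subset R$ be the set of elements whose images in $\overline A$ are monomials in $s$. Lift generators of $\gotha$ to $a_j\in R$, with $a_0$ generating $\gotha\overline A$. Let $R_1$ be the localization of $R[a_j/a_0]$ at the center of $v$, and put $\gothp_1=R_1\cap\gothp R_\gothp$. Then $R_1\subseteq T^{-1}R$ and $R_1/\gothp_1=\overline A$. Lift the parameters of $\overline A$ to $R_1$, and put $\sigma=\prod s_j$.

\begin{lemma}\label{L:scale}
Let $N$ be large, let $N_i\geq N$, and put $\tau_i=p_i/\sigma^{N_i}$. There is a chart $A$ for $v$, with $R_1\subseteq A\subseteq R_\gothp$, whose parameters are the $\tau_i$ and the lifted parameters of $\overline A$, and such that $A/(\tau)=\overline A$. Each $f\in T^{-1}R$ lies in $\sigma^{-e}A$, and each $f\in T^{-1}\gothp$ lies in $\sigma^{N-e}(\tau)A$, for all large $N$ and some $e$ depending only on $f$.
\end{lemma}
\begin{proof}
Let the $z_k$ generate $\gothp_1$. They are carried into $(p)R_1$ by some element of $T$, which divides a power $\sigma^e$ modulo $\gothp_1$. Hence $\sigma^ez_k\in(p)+\gothp_1^2$.

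For $N\geq2e$, put $z'_k=z_k/\sigma^{N-e}$, and let $A$ be the localization of $R_1[\tau,z']$ at the center of $v$. The ideal $\gothp'=(\tau,z')$ has quotient $\overline A$, and $A_{\gothp'}=R_\gothp$. Dividing the relations above by $\sigma^N$ gives $z'_k\in(\tau)+\gothp'^2$. So $\gothp'=(\tau)$ by Nakayama's lemma. Since $\dim A\geq\dim R_\gothp+\dim\overline A$, the ring $A$ is regular with the stated parameters.

Finally, $\gothp_1\subseteq\sigma^{N-e}(\tau)A$. So any given element of $T$ is a monomial in $s$ on $A$ when $N$ is large. The last assertion follows.
\end{proof}

\begin{prop}\label{P:composite}
Suppose $R_\gothp$ has rank $n$, and Theorem~\ref{T:main} holds in ranks less than $n$. If a foliation has a generator in standard position on $R_\gothp$, then it has one on a chart $A$ for $v$ with $R\subseteq A\subseteq R_\gothp$.
\end{prop}
\begin{proof}
Let $\omega$ be the given generator, with parameters $p=t$ or $p=(t,y)$. Choose $g$ so that its standard expression is defined over $R[1/g]$. Write the reduction of $\omega_1$ as $\sum\lambda_i\dlog p_i+\eta$, with $\eta\in\Omega_{\kappa(\gothp)}$.

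We will choose $\overline A$, and then apply Lemma~\ref{L:scale} with $N_i=2N$ for the parameters $t$ and $N_i=N$ for $y$. For $N$ large, any given element of $\gothp\,\Omega_{T^{-1}R}(\log p)$ lies in $(\tau)\Omega_A(\log\tau,s)$. So we may compute $\omega_1$ modulo $(\tau)$ using any fixed lifts of $\lambda$ and $\eta$ to $T^{-1}R$, together with
\[
\dlog p_i=\dlog\tau_i+N_i\dlog\sigma.
\]
In case (II), let $\tau_t$ and $\tau_y$ be the rescalings of $t$ and $y$. Since $t=\sigma^{2N}\tau_t$, for $N$ large we also have
\[
\sigma^{-N}\omega\equiv\tau_y\,\omega_1\pmod{(\tau_t)\Omega_A(\log\tau_t,s)}.
\]

\emph{Suppose $\lambda\neq0$.} By Lemma~\ref{L:residue}(b), we may normalize at the outset so that the $\lambda_i$ are constants and $\eta$ is closed. Take $\overline A$ sufficiently fine, with $s$ a full system of parameters.

If $\eta\in\Lambda_{\kappa(\gothp)}$, let $\mu$ be its residue on $\overline A$. Then $\omega_1\in\Omega_A(\tau,s)$ has residue $(\lambda,(\mu_j+\sum_iN_i\lambda_i)_j)$. This is nonzero, and is nonresonant for large $N$ by Lemma~\ref{L:toric}(b).

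Otherwise Lemma~\ref{L:closed} gives $\eta\in d\gamma+\Lambda_{\kappa(\gothp)}$, where $\gamma^{-1}$ is a monomial in $s$ with nonzero exponent $m\geq0$. Lift $\gamma$ to a monomial. Then $\omega_1/\gamma\in\Omega_A(\tau,s)$ has residue $(0,-m)$. In either event we obtain standard position, of the same type as on $R_\gothp$.

\emph{Suppose $\lambda=0$.} We are then in case (I), and $\eta$ defines a foliation on the regular scheme $Z=\Spec(R/\gothp)[1/g]$, whose rank is less than $n$. Choose $g$ so that $\eta$ vanishes nowhere on $Z$. Apply Theorem~\ref{T:res} and then Theorem~\ref{T:main}. This gives a regular $Z$-admissible blowup of $\Spec R/\gothp$, on which the complement of $Z$ is an SNC divisor and $\eta$ is simple with respect to this divisor.

Let $\overline A$ be its local ring at the center of $\overline v$, and let $s$ be the equations of the components of the divisor. By Lemma~\ref{L:standard}, $s^m\eta$ is in standard position for some integer vector $m$. For large $N$, the form $s^m\omega$ is congruent to a lift of $s^m\eta$ modulo $(\tau)\Omega_A(\log\tau,s)$. It is therefore in standard position, for the divisor defined by the $\tau_i$ and the $s_j$.
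\end{proof}

\section{From local to global}\label{sec:global}

\subsection{Localization}

Given $(X,D,U)$ as in Theorem~\ref{T:main}, a \emph{model} is a regular $U$-admissible blowup on which the inverse image of $D\cup(X\setminus U)$ is an SNC divisor. We call this divisor the \emph{boundary}, and understand simplicity with respect to it. The next lemma is Temkin's argument \cite[\S2.3]{temkin}, with constructible sets in place of open sets.

\begin{lemma}\label{L:localize}
Suppose the following holds for every model $X'$ and every $\zeta\in X\setminus U$. If $W=X'\times_X\Spec\widehat\calO_{X,\zeta}$ is simple outside its closed fiber, then some blowup of $W$ centered in the closed fiber is regular, has SNC boundary, and is simple everywhere. Then $X$ has a model which is simple everywhere.
\end{lemma}
\begin{proof}
By Lemma~\ref{L:persist}, the nonsimple locus of a model is closed in the constructible topology, and so is its image in $X$. Choose a model $X'$ for which the Zariski closure $Z$ of this image is minimal. Suppose $Z$ is nonempty, and let $\zeta$ be the generic point of one of its components.

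The scheme $W$ is regular and $d$-\'etale over $X'$. Its points outside the closed fiber do not lie over $Z$, so they are simple by Lemma~\ref{L:persist}. The hypothesis thus supplies an ideal on $W$. This ideal contains a power of $\gothm_\zeta$, so it comes from an ideal on $X'$ whose zero locus lies over the closure of $\zeta$.

Blow up that ideal. The completed local rings at points over $\zeta$ are those of the blowup of $W$. So these points are regular and simple, with SNC boundary. Theorem~\ref{T:res} restores a model without changing them, and without changing anything outside the inverse image of the closure of $\zeta$. The nonsimple locus of the new model has image in $Z\setminus\{\zeta\}$. Since this image is closed in the constructible topology, its Zariski closure consists of specializations of its points, and so omits $\zeta$. This contradicts minimality.
\end{proof}

\subsection{Compactness}

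\begin{convention}\label{C:global}
Assume Theorem~\ref{T:main} in ranks less than $n$. Let $B$ be a complete differential local ring of rank $n$ and positive dimension, with a foliation $\calF$. Let $W$ be a regular blowup of $\Spec B$, with an SNC divisor $D$ containing the closed fiber. Let $U$ be the complement of the closed fiber, and assume that $(\calF,D)$ is simple on $U$.

We will construct a simple model of $(W,D,U)$. After blowing up $\gothm_B$ and applying Theorem~\ref{T:res}, we may assume that the closed fiber is a divisor.
\end{convention}

\begin{defn}
A point $\zeta$ of a $U$-admissible blowup $W_1$ of $W$ is \emph{covered} if there are morphisms $W_1\leftarrow V\to Y$ of $B$-schemes of finite type, and a point $\zeta'\in V$ over $\zeta$, such that:
\begin{enumerate}
\item[(a)] $V\to W_1$ is flat and quasi-finite;
\item[(b)] both morphisms are \'etale on the inverse image of $U$ in $V$;
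\item[(c)] $Y$ is integral, regular, and generically finite and dominant over $B$, and $\calF$ is simple at the image of $\zeta'$ in $Y$ for some SNC divisor.
\end{enumerate}
\end{defn}

By base change, every point lying over a covered point is covered. By Lemma~\ref{L:persist} and Chevalley's theorem, the covered points form an open set in the constructible topology.

\begin{prop}\label{P:cover}
There is a model $W_0$ of $W$ all of whose points are covered.
\end{prop}
\begin{proof}
The valuations of $\Frac B$ centered on $W$ form a compact space in the patch topology \cite[Theorem~2.3.3]{kedlaya-part2}. The map taking a valuation to its center on a blowup is surjective, and is continuous for the constructible topology. It therefore suffices to find, for each $v$, a $U$-admissible blowup on which the center of $v$ is covered. Indeed, finitely many of these blowups then account for all valuations, and any model dominating them will do.

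If $v$ is centered in $U$, take $V=Y=U$. Otherwise let $\Spec R$ be an affine neighborhood of its center on which the closed fiber has an equation $\varpi$. Let $w$ be the coarsening of $v$ with ring $\gotho_v[1/\varpi]$. Its center $\gothp$ lies in $U$.

If $\gothp\neq0$, Lemma~\ref{L:standard} and Proposition~\ref{P:composite} give a chart $A$ for $v$ on which $\calF$ is simple, with $R\subseteq A\subseteq R_\gothp$.

If $\gothp=0$, then $w$ is trivial. So the height 1 coarsening of $v$ is positive on $\varpi$, and dominates $B$. Extend $v$ to an algebraic closure, and apply Proposition~\ref{P:height1} to this coarsening. The resulting chart is a local ring of an integral projective $B$-scheme. Apply Proposition~\ref{P:composite} to an affine neighborhood of the center of $v$ on that scheme. We again obtain a chart $A$ for $v$ on which $\calF$ is simple, now in a finite extension of $\Frac B$.

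In both cases, write $A$ as a local ring of a regular integral affine $B$-scheme $Y$ of finite type. Let $R'\subseteq\gotho_v$ be generated by $R$ and $\calO(Y)$. There is $J\in R'$ with $w(J)=0$ such that $R'[1/J]$ is \'etale over both $R$ and $\calO(Y)$. In the first case this holds because all three rings have localization $R_\gothp$, and in the second it holds by generic \'etaleness. By the definition of $w$, we have $\varpi^N/J\in\gotho_v$ for some $N$.

The scheme $\Spec R'[\varpi^N/J]$ satisfies (b), and $v$ is centered on it. By the flattening theorem \cite[Th\'eor\`eme~5.2.2]{rg}, its strict transform $V$ under some $U$-admissible blowup $W_1\to W$ is flat over $W_1$. Being generically finite, it is quasi-finite. The center of $v$ on $V$ shows that the center of $v$ on $W_1$ is covered.
\end{proof}

\subsection{Resolution of the formal separatrices}

\begin{prop}\label{P:finish}
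In the setting of Convention~\ref{C:global}, $W$ has a model which is simple everywhere.
\end{prop}
\begin{proof}
We check the hypothesis of Lemma~\ref{L:localize} for the model $W_0$ of Proposition~\ref{P:cover}. Let $\zeta\in W_0\setminus U$ and put $B_0=\widehat\calO_{W_0,\zeta}$. Let $T$ be the base change to $B_0$ of a model of $W_0$, and let $D_T$ be its boundary. Assume that $T$ is simple outside its closed fiber.

Choose $V,Y,\zeta'$ showing that $\zeta$ is covered. Let $B'$ be the completed local ring of $V$ at $\zeta'$, and $C$ that of $Y$ at the image of $\zeta'$. Then $B'$ is finite flat over $B_0$. Over $U$, the scheme $\Spec B'$ is \'etale over $\Spec B_0$ and $d$-\'etale over $\Spec C$.

Let $\omega_1$ be a simple generator over $C$, and let $f$ be the product of the parameters along which it has a pole. Put
\[
h=\operatorname{Norm}_{B'/B_0}(f).
\]
A $d$-\'etale morphism cannot map a point to a point of larger codimension. So $f$ is nonzero at every generic point of $\Spec B'$, and $h\neq0$. For the same reason, each component of $V(f)\subset\Spec B'$ lying generically over $U$ dominates a polar component of $\omega_1$. It is therefore invariant, and so is its image in $\Spec B_0$.

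Let $H$ be the union of the components of $V(h)\subset T$ not contained in $D_T$. We have shown that these components are invariant. By Lemma~\ref{L:invariant}, outside the closed fiber $H$ is regular and $D_T\cup H$ is an SNC divisor. Theorem~\ref{T:res} thus gives a regular blowup $T'\to T$, centered in the closed fiber, on which the inverse image $D'\cup H'$ is an SNC divisor. Here $D'$ is the inverse image of $D_T$, and $H'$ is the strict transform of $H$. The divisor $H'$ is regular: two of its components could meet only inside $D'$, which normal crossings forbids.

It remains to show that each point $x$ of the closed fiber of $T'$ is simple. Put $A=\widehat\calO_{T',x}$, and choose parameters $s$ including equations of the components of $D'\cup H'$. The finite algebra $B'\otimes_{B_0}A$ is \'etale outside $D'$. By Abhyankar's lemma, it maps to a complete regular local ring $A'$, obtained from $A$ by a finite residue field extension and by extracting roots of the equations of $D'$. We obtain a local homomorphism $C\to A'$ compatible with $d$.

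Since $f$ divides $h$, and $h$ is a monomial on $A$, each polar parameter of $\omega_1$ becomes a monomial on $A'$ supported on $D'\cup H'$. Hence $\omega_1$ pulls back to an element of $\Omega_A(\log(D'\cup H'))\otimes A'$. If the residue of $\omega_1$ is nonzero, the pullback has nonzero nonresonant residue. If it is zero, then $\omega_1$ has no poles and has nonzero image in $\Omega_{\kappa_C}$. The pullback then has zero residue and nonzero image in $\Omega_{\kappa_{A'}}$.

In either case, one coefficient of the pullback in a basis of $\Omega_A(s)$ is a unit. Divide by it. Since $\calF$ is defined over $\Frac A$, the resulting coefficients lie in $A'\cap\Frac A=A$. This gives a simple generator over $A$, whose only possible pole outside $D'$ is $H'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We use induction on the rank, the case of rank $0$ being trivial. Each scheme $W$ in the hypothesis of Lemma~\ref{L:localize} is as in Convention~\ref{C:global}. Proposition~\ref{P:finish} verifies that hypothesis, and the lemma gives the theorem.
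\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:germ}]
Choose a closed polydisc $\overline\Delta$ around $0$ near which $\omega$ is defined. Let $X$ be the spectrum of the ring of functions holomorphic near $\overline\Delta$, and take $D=\emptyset$. Let $U$ be the complement of the zero locus of $\omega$. The foliation is simple on $U$, by the observation after Lemma~\ref{L:persist}. Apply Theorem~\ref{T:main}, and form the corresponding analytic blowup over the interior $\Delta$. Its completed local rings are those of $X'$ at closed points, so Proposition~\ref{P:normal} gives the stated normal forms.
\end{proof}

\end{document}
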